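\documentclass[a4paper,oneside]{amsart}

\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[dfn]{Proposition}
\newtheorem{lem}[dfn]{Lemma}

\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\renewcommand{\H}{\mathbf{H}}
\renewcommand{\a}{\mathfrak{a}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\h}{\mathfrak{h}}
\renewcommand{\k}{\mathfrak{k}}
\renewcommand{\l}{\mathfrak{l}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\su}{\mathfrak{su}}
\renewcommand{\sp}{\mathfrak{sp}}
\newcommand{\f}{\mathfrak{f}_4^{-20}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\I}{\sqrt{-1}\,}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
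\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Tr}{Tr}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\renewcommand{\bar}{\overline}

\title[Semi-simple Lie groups preserving a field of convex cones]{Semi-simple Lie groups preserving a field of convex cones on a compact manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $n\geq 3$, we determine up to local isomorphism the semi-simple Lie groups without compact factor that act on a compact $n$-manifold preserving a continuous field of strictly convex cones, or of $C^1$ convex cones. They are the groups found by Pecastaing in conformal Lorentz geometry, together with $\mathrm{Sp}(1,k)$ when $n\geq k(2k+3)$ and $F_4^{-20}$ when $n\geq 26$. The additional groups disappear when the cones are $C^{1,\epsilon}$ with $\epsilon>1/3$, or $\beta$-convex with $\beta<4$. Both exponents are optimal.
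\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Zimmer showed in 1986 that a non-compact simple Lie group of isometries of a compact Lorentz manifold is locally isomorphic to $\mathrm{SL}(2,\R)$ \cite{Z86}. Many more groups appear if only the light cones have to be preserved, because $\mathrm{PO}(2,n)$ acts conformally on the Einstein universe of dimension $n$. Zimmer bounded their real rank by $2$ \cite{Z87}, and the case of equality was studied in \cite{BN,FZ,BFM}. Pecastaing then completed the classification.

\begin{thm*}[\cite{P15}; \cite{P19}, Theorem 3]
A semi-simple Lie algebra without compact factor is the Lie algebra of a group of conformal transformations of some compact Lorentz manifold of dimension $n\geq3$ if and only if it embeds into $\so(2,n)$. These algebras are
\begin{equation}\label{eq:list}
\begin{gathered}
\so(1,k)\ \ (2\leq k\leq n),\qquad \su(1,k)\ \ (2\leq k\leq n/2),\qquad \so(2,k)\ \ (2\leq k\leq n),\\
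\so(1,k)\oplus\so(1,k')\ \ (k,k'\geq2,\ k+k'\leq\max(n,4)).
\end{gathered}
\end{equation}
\end{thm*}

Later work has dealt with the geometry of the manifold \cite{P18}, with solvable groups \cite{P23} and with other signatures \cite{P19,MN}. It concerns smooth fields of quadratic cones, which are rigid geometric structures and carry a Cartan connection. Causality, however, makes sense for any continuous field of convex cones (see \cite{FS,Min}). The purpose of this article is to classify the groups when the cones are not assumed to be quadratic, nor to vary smoothly.

By a \textit{cone} in a Euclidean vector space we mean a non-empty open convex cone $C$ whose closure contains no line. Its dual $C^*$ is the set of linear forms that are positive on $\bar C\setminus\{0\}$. A non-zero form $\xi\in\partial C^*$ \textit{supports} $C$ at $u\in\partial C\setminus\{0\}$ if $\xi(u)=0$. The cone is \textit{strictly convex} if every such form supports it along a single ray. It is $C^1$ if every boundary ray lies in a single supporting hyperplane, that is, if $C^*$ is strictly convex. These notions have quantitative versions \cite{Ben}. The cone is \textit{$\beta$-convex}, respectively $C^{1,\epsilon}$, if there is $c>0$ such that
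\[
\xi(u')\geq c\,\|u\wedge u'\|^{\beta},\qquad\text{respectively}\qquad \xi(u')\leq c\,\|u\wedge u'\|^{1+\epsilon},
\]
whenever $u,u'\in\partial C$ are unit vectors and $\xi$ is a unit form supporting $C$ at $u$. A Lorentz cone is $2$-convex and $C^{1,1}$. By Legendre duality, the dual of a $C^{1,\epsilon}$ cone is $(1+1/\epsilon)$-convex.

A \textit{cone structure} on a manifold $M$ is a field of pairs of opposite cones $\pm C_x\subset T_xM$ whose traces on the unit spheres are continuous in $x$ for the Hausdorff distance. Every semi-simple Lie algebra preserves such a structure on some compact manifold. Indeed, $\mathrm{SL}(N,\R)$ acts on the Hopf manifold $(\mathrm{Sym}^2\R^N\setminus\{0\})/\langle 2\,\mathrm{id}\rangle$ and preserves the field of positive definite cones. These cones have both faces and corners. Our main result is the classification when one of these two features is ruled out.

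\begin{thm}\label{thm:main}
Let $H$ be a connected semi-simple Lie group without compact factor, acting smoothly and locally faithfully on a compact connected manifold $M$ of dimension $n\geq3$. Suppose that $H$ preserves a cone structure whose cones are all strictly convex, or are all $C^1$. Then $\h$ is isomorphic to
\begin{itemize}
\item one of the subalgebras \eqref{eq:list} of $\so(2,n)$, or
\item $\sp(1,k)$, with $k\geq2$ and $k(2k+3)\leq n$, or
\item $\f$, with $26\leq n$.
\end{itemize}
Conversely, each of these Lie algebras occurs in dimension $n$, for a cone structure whose cones are at the same time $4$-convex and $C^{1,1/3}$.
\end{thm}

Any improvement of either exponent eliminates the last two items.

\begin{thm}\label{thm:round}
In the setting of Theorem \ref{thm:main}, suppose that each cone is $\beta$-convex for some $\beta<4$, or that each cone is $C^{1,\epsilon}$ for some $\epsilon>1/3$. Then $\h$ embeds into $\so(2,n)$.
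\end{thm}

The exponents and constants in Theorem \ref{thm:round} may depend on the point. In particular, the conclusion of Pecastaing's theorem holds for continuous Lorentz metrics, and for all continuous fields of convex cones with $C^2$ boundary. By Theorem \ref{thm:main}, it fails for $\beta=4$ and $\epsilon=1/3$ exactly when $n\geq14$. We do use that the action is smooth, and we do not treat actions that are merely $C^1$.

There is no Cartan connection in our setting, so the embedding theorem of \cite{BFM}, on which \cite{P15} rests, does not apply. We keep from \cite{BN,P15,P19} the idea of working at a point whose isotropy algebra is normalized by a maximal split solvable subgroup. We then study the Lyapunov exponents at this point with tools from convex projective geometry. The exact bound for $\sp(1,k)$ comes from a lemma on modules over quaternionic Heisenberg algebras. The examples are Hopf manifolds. Their cones are analogues, for connected groups, of the strictly convex domains with $C^1$ boundary that Danciger, Gu\'eritaud and Kassel attach to Anosov subgroups \cite{DGK}.

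\subsection*{Conventions and notations}

Lie algebras are written in fraktur. Until Section \ref{ss:examples}, $H$ and $M$ are as in Theorem \ref{thm:main}. Passing to the universal cover of $H$ and if necessary to a double cover of $M$, we assume that $H$ preserves a continuous field of single cones $C_x$. We fix a Riemannian metric on $M$. The singular values of a linear map are denoted by $\sigma_1\geq\dots\geq\sigma_n$. The signs $\lesssim$ and $\approx$ stand for inequality and equality up to uniform positive factors.

\section{Background}

\subsection{Linear maps between cones}

The three lemmas below adapt to families of cones some well-known properties of the automorphisms of one cone. These go back to Benz\'ecri \cite{Bz}, Benoist \cite{Ben} and Guichard \cite{Gui}.

\begin{lem}\label{lem:limit}
Let $C_i\to C$ and $C'_i\to C'$ be cones, and let $g_i$ be linear isomorphisms with $g_iC_i=C_i'$ and $g_i/\|g_i\|\to g$. Then $\Ker g\cap C=\emptyset$. If $g(C)$ meets $C'$, then $g$ is invertible. If $g$ is not invertible and $C'$ is strictly convex, the image of $g$ is a line spanned by a vector of $\partial C'$.
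\end{lem}

\begin{proof}
We have $g(\bar C)\subset\bar{C'}$. If $g$ killed a vector of $C$, we would have $\pm gw\in\bar{C'}$ for all small $w$, hence $g=0$. If $g$ is not invertible, a limit $g'$ of $g_i^{-1}/\|g_i^{-1}\|$ satisfies $g'g=0$. The first assertion, applied to $g'$, gives $g(C)\subset\partial C'$. Since $g(C)$ is convex and open in the image of $g$, the last assertion follows.
\end{proof}

\begin{lem}\label{lem:extreme}
Let $(g^t)$ be a continuous flow of automorphisms of a vector bundle over a compact metric space, preserving a continuous field of strictly convex cones. Consider an invariant probability measure on the base, whose Lyapunov exponents are almost everywhere constant and not all equal. At almost every $x$, the Lyapunov spaces $E_+$ and $E_-$ of the largest and smallest exponents are lines, spanned by vectors $v_\pm\in\partial C_x$. The sum $E'_\pm$ of the Lyapunov spaces other than $E_\pm$ meets $\bar{C_x}$ exactly in the ray of $v_\mp$.
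\end{lem}

\begin{proof}
Write $g^t_x$ for the restriction of $g^t$ to the fiber at $x$. Any limit of $g_x^t/\|g_x^t\|$ as $t\to\pm\infty$ kills $E'_\pm$. By Lemma \ref{lem:limit} and strict convexity, it has rank one and its kernel contains at most one ray of $\bar{C_x}$. Any limit of $(g_x^t)^{-1}/\|(g_x^t)^{-1}\|$ has its image in $E_\mp$, because the angles between Lyapunov spaces decay subexponentially. So $E_\mp$ contains a ray of $\partial C_x$, spanned by a vector $v_\mp$, and this is the only ray of $\bar{C_x}$ in $E'_\pm$. These two fields of rays are therefore measurable and invariant.

The kernel of a limit of $g_x^t/\|g_x^t\|$ as $t\to+\infty$ contains $v_-$, so it does not contain $v_+$. Let $b(t,x)$ be the norm of the map induced by $g^t_x$ modulo $\R v_+$, divided by the norm of $g^t_x$ on $\R v_+$. Since the limits have rank one, $b(t,x)\to0$. Hence there are $N$ and a set of positive measure on which $b(t,\cdot)\leq1/2$ for all $t\geq N$. The function $b$ is submultiplicative, and returns to this set have positive frequency, so $b$ decays exponentially there. Thus all the exponents modulo $\R v_+$ are smaller than that of $v_+$, and $E_+=\R v_+$. Reversing time gives $E_-=\R v_-$.
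\end{proof}

\begin{lem}\label{lem:gap}
Consider a compact family of cones that are $\beta$-convex with a common constant. If a linear isomorphism $g$ maps one of them onto another, then $\sigma_1/\sigma_2$ and $\sigma_{n-1}/\sigma_n$ are both $\gtrsim(\sigma_1/\sigma_n)^{1/\beta}$.
\end{lem}

\begin{proof}
Say $gC=C'$. Choose a ball $B$ of fixed radius around a unit vector, and a unit form $\eta$, lying uniformly inside $C$ and $C^*$ respectively. By the first assertion of Lemma \ref{lem:limit}, $\|gw\|\approx\sigma_1$ for $w\in B$, and $\|\eta\circ g^{-1}\|\approx1/\sigma_n$. Write $\eta\circ g^{-1}$ as a sum of two elements of $\partial C'^*$, and normalize the larger one. We get a unit supporting form $\xi$ with $\xi(gw/\|gw\|)\lesssim\sigma_n/\sigma_1$ on $B$. By convexity, the inequality defining $\beta$-convexity extends to unit vectors $u'\in C'$, with another constant. So the angular diameter of $gB$ is $\lesssim(\sigma_n/\sigma_1)^{1/\beta}$. This diameter is also $\gtrsim\|\Lambda^2g\|/\sigma_1^2=\sigma_2/\sigma_1$. The other estimate follows by considering $g^{-1}$.
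\end{proof}

\subsection{Zeros of order two}

The next statement, of Liouville type, says that special conformal transformations exist only for quadratic cones.

\begin{prop}\label{prop:liouville}
Suppose that the vector field of some $X\in\h$ reads $B(y,y)+O(|y|^3)$ in a chart centered at $x$, where $B\neq0$ is symmetric and bilinear. Then the local flow of $y\mapsto B(y,y)$ preserves the constant field $C_x$, and $C_x$ is a Lorentz cone.
\end{prop}

\begin{proof}
Put $C=C_x$. The flow of $s^{-2}X(sy)$ preserves the field $y\mapsto C_{sy}$. Letting $s\to0$ proves the first claim. Differentiating in time, we see that each $L_w=B(w,\cdot)$ generates a group of automorphisms of $C$. Set $\tau(w)=\Tr L_w$.

\textit{The form $\tau$ is not zero.} The function $\varphi(u)=\int_{C^*}\e^{-\xi(u)}d\xi$ on $C$ has a positive definite Hessian and is invariant under unimodular automorphisms. If $\tau=0$, then $d\varphi_u(B(u,w))=0$ for all $u\in C$ and all $w$. Differentiating $d\varphi_u(B(u,u))=0$ along $w$ then gives $\mathrm{Hess}\,\varphi_u(w,B(u,u))=0$, whence $B=0$.

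\textit{If $u\in\partial C$ and $\tau(u)\neq0$, then $B(u,u)\in\R u$.} Let $\xi$ support $C$ at $u$. For every $w$, the function $\xi(\e^{tL_w}u)$ is minimal at $t=0$, so $\xi\circ L_u=0$. If $C$ is strictly convex, $\e^{tL_u}$ preserves the ray $\bar C\cap\Ker\xi$ and we are done. Suppose that $C$ is $C^1$. As $L_u$ is singular with non-zero trace, the exponents of $\e^{tL_u}$ are not all equal. By Lemma \ref{lem:extreme}, applied to $C^*$ over a point, the extreme Lyapunov spaces of the dual flow are spanned by supporting forms $\xi_\pm$, and the fixed form $\xi$ is a multiple of one of them. Up to reversing time, $u$ has no component on the top Lyapunov line. If $u$ were not on the bottom line, a limit of $\e^{tL_u}u/\|\e^{tL_u}u\|$ as $t\to+\infty$ would be killed by both $\xi_+$ and $\xi_-$. This is impossible for a $C^1$ cone, so $u$ is an eigenvector of $L_u$.

The cubic map $P(u)=u\wedge B(u,u)$ therefore vanishes on $\partial C\setminus\Ker\tau$. It is not identically zero. Otherwise $B(u,u)=\ell(u)u$ for a linear form $\ell\neq0$, and for $0\neq w\in\Ker\ell$ the group $\e^{tL_w}$ would have a whole affine line as an orbit in $C$. Let $q$ be the greatest common divisor of the components of $P$. The zero set of $P/q$ has codimension at least $2$, so $q$ vanishes on $\partial C\setminus\Ker\tau$. Moreover $\deg q\leq2$, since $u\wedge P(u)=0$ and $n\geq3$ prevent $P/q$ from being constant.

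Fix $o\in C$ with $q(o)\tau(o)\neq0$. A $3$-dimensional subspace through $o$ cuts out of $C$ a convex domain of a projective plane, whose boundary lies in the union of the curve $\{q=0\}$ and a line. This domain is strictly convex or $C^1$, so its boundary is a non-degenerate conic. Hence $\pm q$ is a Lorentz quadratic form and $C$ is one of its time cones.
\end{proof}

\subsection{Orbits of smallest dimension}\label{ss:orbits}

Fix a Cartan involution $\theta$ of $\h$, a Cartan subspace $\a$ and an ordering of the restricted roots. Let $\s$ be the sum of $\a$ and the positive root spaces, and $S<H$ the corresponding connected subgroup. Let $\h_x$ be the isotropy algebra at $x$ and $\rho_x:\h_x\to\mathfrak{gl}(T_xM)$ the isotropy representation.

\begin{lem}\label{lem:thurston}
The representation $\rho_x$ is faithful on every ideal of $\h$ contained in $\h_x$.
\end{lem}

\begin{proof}
By Thurston's stability theorem (\cite{Th}, see also \cite{CG}), a connected simple Lie group that fixes a point with trivial differential acts trivially near this point. For a simple factor of $H$, the set of such points is thus open and closed. It is empty because the action is locally faithful.
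\end{proof}

The set of points where $\dim\h_x$ is maximal is compact and $H$-invariant, and $x\mapsto\h_x$ maps it continuously to a Grassmannian. The group $\Ad(S)$ is connected and triangularizable over $\R$, so it fixes a point $\l$ of the compact image. \textit{We keep this subalgebra $\l$ throughout}, and we set
\[
F=\{x\in M:\ \h_x=\l\}.
\]
This is the common zero set of the vector fields of $\l$. It is compact and invariant under the normalizer of $\l$, which contains $S$. Over $F$, the tangent spaces of the $H$-orbits form a trivial subbundle $F\times\h/\l$ of $TM$, on which $S$ acts through $\Ad$.

Let $\mu$ be a probability measure on $F$ that is invariant and ergodic under $\exp\a$. Oseledets' theorem for commuting flows gives, at a $\mu$-generic point $x$, a decomposition
\[
T:=T_xM=\bigoplus_\lambda T_\lambda
\]
indexed by finitely many forms $\lambda\in\a^*$, such that $\e^{ta}$ has exponent $\lambda(a)$ on $T_\lambda$. The weight space of weight $\lambda$ in $\h/\l$ lies in $T_\lambda$. For $X\in\l$ and $w\in T$, we write $Xw$ for $\rho_x(X)w$. If $X\in\l$ has weight $\gamma$, then
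\begin{equation}\label{eq:raise}
XT_\lambda\subset T_{\lambda+\gamma}.
\end{equation}
Indeed, $D_x\e^a\circ\rho_x(X)=\e^{\gamma(a)}\rho_{\e^ax}(X)\circ D_x\e^a$, and $\rho_y(X)$ is bounded for $y\in F$.

The parity assertion in the next lemma is familiar for parabolic automorphisms of a convex domain \cite{CLT}.

\begin{lem}\label{lem:unipotent}
Let $a\in\a$. If the exponents of $\e^{ta}$ are not all equal, its top and bottom Lyapunov spaces $T_+$ and $T_-$ are lines. If $X\in\l$ has a weight $\gamma$ with $\gamma(a)>0$ and $\rho_x(X)\neq0$, then $X^qT_-=T_+$ for some even $q>0$.
\end{lem}

\begin{proof}
Both statements are equivalent to their analogues for $T^*M$, so we may assume that the cones are strictly convex. The first is then part of Lemma \ref{lem:extreme}. For the second, \eqref{eq:raise} shows that the exponents are not all equal and that $R=\rho_x(X)$ is nilpotent. Let $q$ be maximal with $R^q\neq0$. The normalized limits of $\e^{tR}$ as $t\to\pm\infty$ are positive multiples of $(\pm1)^qR^q$, and both preserve $\bar{C_x}$. So $q$ is even. By Lemma \ref{lem:limit}, the image of $R^q$ is spanned by a boundary vector. This vector has no component on $T_-$, so it spans $T_+$ by Lemma \ref{lem:extreme}. Finally $\Ker R^q$ avoids $C_x$ and contains $T_+$, so by strict convexity it does not contain $T_-$.
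\end{proof}

\section{Proof of the main theorems}

Sections \ref{ss:prelim} to \ref{ss:dimension} deal with real rank $1$, and Section \ref{ss:rank2} with higher rank. Propositions \ref{prop:exclusion}, \ref{prop:dk} and \ref{prop:rank2} give Theorem \ref{thm:round}. Propositions \ref{prop:dk}, \ref{prop:f4}, \ref{prop:sp} and \ref{prop:rank2} give the direct part of Theorem \ref{thm:main}. The converse is proved in Section \ref{ss:examples}.

\subsection{Preliminaries in real rank $1$}\label{ss:prelim}

Let $\h$ be $\so(1,k)$, $\su(1,k)$, $\sp(1,k)$ or $\f$, with $k\geq2$. Put $d=1,2,4$ or $8$ accordingly, and $k=2$ in the last case. A suitable $A\in\a$ defines a grading by the eigenvalues of $\ad A$:
\[
\h=\h_{-2}\oplus\h_{-1}\oplus\h_0\oplus\h_1\oplus\h_2,\qquad \dim\h_{\pm1}=d(k-1),\qquad\dim\h_{\pm2}=d-1 .
\]
The algebra $\h_0=\a\oplus\m$ acts faithfully on $\h_1$, and $\m$ acts by skew-symmetric maps. We have $[X,\h_1]=\h_2$ for $0\neq X\in\h_1$, and $[\theta Y,Y]$ spans $\a$ for $0\neq Y\in\h_i$, $i\neq0$. We put $a^t=\e^{tA}$ and identify an exponent $\lambda$ with the number $\lambda(A)$. The following fact is close to Observation 2 of \cite{P19}.

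\begin{lem}\label{lem:subalgebra}
A proper subalgebra of $\h$ normalized by $S$ is contained in $\h_0\oplus\h_1\oplus\h_2$.
\end{lem}

\begin{proof}
The subalgebra is graded. If it contains some $Y\neq0$ of negative degree, it contains $[\theta Y,Y]$, hence $\a$, hence $\s$. The corresponding subgroup then contains $S$ and moves the fixed point of $S$ in the sphere at infinity of the symmetric space. As $S$ is transitive on the complement of this point, the subgroup is transitive on the sphere. So the subalgebra also contains $\h_{-1}$ and $\h_{-2}$, and it equals $\h$.
\end{proof}

Suppose now that $d\geq4$. We set
\[
U=\l\cap\h_1,\qquad \l_0=\l\cap\h_0 .
\]
Then $[\l_0,\h_1]\subset U$. Consequently $\l\subset\h_2$ if $U=0$. If $U\neq\h_1$, then $\l_0$ lies in $\m$ and kills $U^\perp\subset\h_1$, because the elements of $\h_0\setminus\m$ are invertible on $\h_1$. Let $\lambda_\pm$ be the extreme exponents, $m=\lambda_+-\lambda_-$, and $0\neq v\in T_-$. We call $T_{\lambda_-+i}$ the \textit{level} $i$ of $T$.

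\begin{prop}\label{prop:levels}
Suppose that $d\geq4$ and $U\neq0$. Then $\h_2\subset\l$, the number $m$ is a positive multiple of $4$, and $X^mv\neq0$ and $Z^{m/2}v\neq0$ for all non-zero $X\in U$ and $Z\in\h_2$.
\end{prop}

\begin{proof}
We have $\h_2=[U,\h_1]\subset\l$. By Lemma \ref{lem:unipotent} and \eqref{eq:raise}, it suffices to show that $\rho_x(X)$ and $\rho_x(Z)$ are not zero. If $\l=\h$, this is Lemma \ref{lem:thurston}. Otherwise $\h_{-2}\oplus\h_{-1}$ injects into $\h/\l\subset T$, and $[X,\h_{-2}]\neq0$ gives $\rho_x(X)\neq0$.

Suppose that $\rho_x(Z)=0$. Then $[Z,\h]\subset\l$, so $\l$ contains $A$, a multiple of $[Z,\theta Z]$. As $\rho_x(A)\neq0$, the $2$-jet of $Z$ at $x$ is not zero. By Proposition \ref{prop:liouville}, $\rho_x(A)\in\mathfrak{co}(1,n-1)$. The flow of such an element has at most one multiple exponent, whereas $-1$ and $-2$ are both multiple.
\end{proof}

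\subsection{Exclusion of $\sp(1,k)$ and $\f$ beyond the critical exponents}

\begin{prop}\label{prop:exclusion}
Under the hypotheses of Theorem \ref{thm:round}, $\h$ is neither $\sp(1,k)$, $k\geq2$, nor $\f$.
\end{prop}

\begin{proof}
Suppose the contrary. Let $E$ be $TM$ or $T^*M$, chosen so that each of its cones is $\beta$-convex for some $\beta<4$. Let $F_0\subset F$ be a minimal closed $S$-invariant set. It is the union of the closed sets on which the cone is $(4-1/i)$-convex with constant $1/i$. By Baire's theorem one of them has interior in $F_0$, and finitely many of its $S$-translates cover $F_0$. So Lemma \ref{lem:gap} applies over $F_0$ with a single $\beta<4$.

If $U\neq0$, take $\mu$ supported on $F_0$. By Lemma \ref{lem:gap}, each extreme exponent is at distance at least $m/\beta>1$ from all the others. But $\lambda_-+1$ is an exponent of $TM$ by Proposition \ref{prop:levels}.

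So $U=0$. The weights $1$ and $-2$ are then multiple in $\h/\l$. Hence the singular values of $a^t$ on $E|_{F_0}$ satisfy $\sigma_2/\sigma_{n-1}\gtrsim\e^{3t}$ for $t\geq0$. With Lemma \ref{lem:gap}, this gives
\begin{equation}\label{eq:domination}
\sigma_1/\sigma_2\gtrsim\e^{\kappa t},\qquad\sigma_{n-1}/\sigma_n\gtrsim\e^{\kappa t},\qquad\text{where }\kappa=\frac3{\beta-1}>1 .
\end{equation}
Over a compact base, a uniform exponential gap between consecutive singular values implies a dominated splitting \cite[Theorem A]{BG}. We get continuous, everywhere distinct, $a^t$-invariant line bundles $E_\pm$ over $F_0$, such that $\|a^t|_{E_-}\|\approx\sigma_n(a^t)$ for $t\geq0$ and $\|a^t|_{E_+}\|\approx\sigma_n(a^t)$ for $t\leq0$. They are the images of normalized limits of $a^t$. By Lemma \ref{lem:limit}, they are spanned by unit vectors $v_\pm$ on the boundaries of the cones.

Let $u^s=\e^{sX}$ with $0\neq X\in\h_1$. We claim that $u^s$ preserves $E_+$ and $E_-$. We have $a^tu^s=u^{\e^ts}a^t$. So when $|s|\leq1$ and $\e^t|s|\leq1$, the actions of $a^t$ on the fibers at $y$ and $u^sy$ differ by bounded maps with bounded inverses. Take $t=-\log|s|$. Unit vectors $w\in u^sE_-(y)$ and $w'\in E_-(u^sy)$ then satisfy
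\[
\sigma_{n-1}\sigma_n\,\|w\wedge w'\|\leq\|a^tw\|\,\|a^tw'\|\lesssim\sigma_n^2 .
\]
By \eqref{eq:domination}, the angle between these two lines is $\lesssim|s|^\kappa$, uniformly in $y$. Cutting $[0,s]$ into $N$ equal parts shows that this angle is $O(N^{1-\kappa})$, so it is zero. For $E_+$ we use the same inequality with $s$ fixed and $t\to-\infty$. This proves the claim.

The function
\[
c(h,y)=\log\|h|_{E_+(y)}\|-\log\|h|_{E_-(y)}\|
\]
is now a continuous additive cocycle for the group generated by the $a^t$ and the $u^s$. From $u^s=a^{\log s}u^1a^{-\log s}$ we get $c(u^s,y)=O(\log s)$ as $s\to+\infty$.

On the other hand, $|c(u^s,y)|\to\infty$ uniformly in $y$. Indeed, $v_++v_-$ is interior to the cone. If $c(u^{s_i},y_i)$ were bounded with $s_i\to\infty$, any normalized limit of the maps $u^{s_i}|_{E_{y_i}}$ would send this vector into the open cone, and so would be invertible by Lemma \ref{lem:limit}. This is impossible, since $\Ad u^s$ is a non-trivial unipotent group on $\h/\l$. Choose $s_0$ such that $|c(u^{s_0},\cdot)|\geq1$ on $F_0$. The sign of $c(u^{s_0},\cdot)$ is constant along each orbit of $u^s$. Hence $|c(u^{Ns_0},y)|\geq N$, which contradicts the logarithmic bound.
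\end{proof}

\subsection{The dimension of the manifold in real rank $1$}\label{ss:dimension}

\subsubsection{Actions of $\so(1,k)$ and $\su(1,k)$}

\begin{prop}\label{prop:dk}
We have $n\geq k$ if $\h=\so(1,k)$, and $n\geq2k$ if $\h=\su(1,k)$.
\end{prop}

\begin{proof}
If $\l=\h$, Lemmas \ref{lem:thurston} and \ref{lem:unipotent} show that $T_-\oplus\h_1T_-\oplus\h_2T_-$ has dimension $dk$. If $\l\neq\h$ and $n<dk$, Lemma \ref{lem:subalgebra} forces $\l=\h_0\oplus\h_1\oplus\h_2$ and $T=\h/\l$. For $d=2$, the exponents are $-2$ and $-1$ and the top one is multiple, contrary to Lemma \ref{lem:unipotent}. For $d=1$, the cone $C_x$ is invariant under $\mathrm{SO}(n)$, which is absurd.
\end{proof}

\subsubsection{Actions of $\f$}

Let $d\geq4$. If $U=0$, then $n\geq\dim\h-(d-1)$, which is more than Theorem \ref{thm:main} claims. \textit{We assume $U\neq0$ until the end of Section \ref{ss:dimension}}, so that Proposition \ref{prop:levels} applies. Let $T^\l$ be the space of vectors of $T$ killed by $\l$. Like $\h/\l$, it is a graded subspace of $T$.

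\begin{lem}\label{lem:extra}
If $U\neq\h_1$, we can choose $\mu$ so that $T^\l\not\subset\h/\l$.
\end{lem}

\begin{proof}
Let $D$ be the normalizer of $\l$ in $H$, so that $(\h/\l)^\l=\dd/\l$. The set of $y\in F$ with $\dim(T_yM)^\l>\dim\dd/\l$ is closed and $D$-invariant. It suffices to show that it is not empty. Suppose it is. By the implicit function theorem, the zero set $F$ of $\l$ is then locally contained in a submanifold of dimension $\dim\dd/\l$. So the $D$-orbits are open in $F$, hence compact. The connected subgroup $L$ with Lie algebra $\l$ is closed and normal in $D$, and the stabilizer in $D/L$ of a point of $F$ is a uniform lattice. Thus $\dd/\l$ is unimodular.

However, $\dd\neq\h$ because $\h$ is simple. By Lemma \ref{lem:subalgebra}, $\s\subset\dd\subset\h_0\oplus\h_1\oplus\h_2$. The trace of $\ad A$ on $\dd/\l$ is therefore $\dim\h_1/U>0$, a contradiction.
\end{proof}

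We make this choice of $\mu$, and we distinguish three cases.
\begin{itemize}
\item[(I)] $\l\neq\h$ and $T_+\not\subset\h/\l$. The vectors $X^mv$ and $Z^{m/2}v$ of Proposition \ref{prop:levels} then remain non-zero in the normal space $T/(\h/\l)$.
\item[(II)] $\l=\h$, or $T_+\subset\h/\l$ and $U=\h_1$. Then $\m\subset\l$. Indeed, if $\l\neq\h$, the only weight of $\h/\l$ that can be simple is $0$. So $\l_0$ is a hyperplane of $\h_0$, and the compact semi-simple algebra $\m$ has no subalgebra of codimension $1$.
\item[(III)] $T_+\subset\h/\l$ and $U\neq\h_1$. Then $\lambda_+=1$ and $U$ is a hyperplane of $\h_1$.
\end{itemize}
The levels $1$ and $m-1$ of $T$ always have dimension at least $\dim U$. This is because $U$ injects into the space of linear maps from level $0$ to level $1$, and into that from level $m-1$ to level $m$.

\begin{prop}\label{prop:f4}
If $\h=\f$, then $n\geq26$.
\end{prop}

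\begin{proof}
Here $\dim\h=52$, and $\m=\so(7)$ acts on $\h_1$ by the spin representation. In case (I), $\dim\h/\l\geq15$ and $T$ has room for more: if $U=\h_1$, the levels $0$, $1$ and $2$ of the normal space contribute at least $1+8+7$, so $n\geq31$.

Suppose that $U\neq\h_1$, in case (I) or (III). Then $\l_0$ lies in the stabilizer $\mathfrak g_2$ of a spinor. So $\dim\l\leq14+7+7$ and $\dim\h/\l\geq24$. The exponent $-2$ is multiple, so $\lambda_-<-2$ and $v\notin\h/\l+T^\l$. With Lemma \ref{lem:extra}, we get $n\geq26$.

In case (II), the levels $0$, $1$, $m-1$ and $m$ contribute at least $18$. Level $2$ contains the irreducible $7$-dimensional $\m$-module $\h_2v$. It also contains the span of the vectors $X^2v$, which is a non-zero quotient of $\mathrm{Sym}^2\h_1$. The irreducible constituents of the latter have dimensions $1$ and $35$. So level $2$ has dimension at least $8$.
\end{proof}

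\subsubsection{Modules over quaternionic Heisenberg algebras}

Let $\h=\sp(1,k)$ and $j=k-1$. Then $\h_1=\H^j$ and $\m=\sp(j)\oplus\sp(1)$. With suitably normalized scalar products, the bracket is given by $\langle[X,Y],Z\rangle=\langle J_ZX,Y\rangle$. Here the maps $J_Z$, $Z\in\h_2$, are the multiplications by imaginary quaternions, and they also describe the action of the factor $\sp(1)$.

Fix a unit vector $Z\in\h_2$ and put $J=J_Z$. For $p\in\h_1$ we have $[p,Jp]=|p|^2Z$, and we set $p^\sharp=p+\I Jp$. The vectors $p^\sharp$ form a copy of the standard representation $\C^{2j}$ of $\sp(j)$. Orthogonal quaternionic lines of $\h_1$ commute. We denote by $\Lambda_r$ the real form of the $\sp(r)$-module $\Lambda^2\C^{2r}/\C$. Its dimension is $\dim\sp(r)-2r-1$.

\begin{lem}\label{lem:heis}
Let $Q\subset\h_1$ be a quaternionic subspace of dimension $r$ over $\H$, and let $\k\subset\sp(Q)$ be a subalgebra. Let $v$ be a vector of a real module over $\k\oplus Q\oplus\h_2$, with $\k v=0$ and $Z^2v\neq0$. Let $\nu$ be the dimension of $\k QQv$, the non-trivial part of the semi-simple $\k$-module $QQv$. Then
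\[
\nu\geq\dim\k-2r,
\]
unless $r\geq1$, $\k=\sp(Q)$ and $\k QQv\simeq\Lambda_r$.
\end{lem}

\begin{proof}
We start with an observation.

$(*)$ \textit{If $p,p'\in Q$ are non-zero and lie in orthogonal quaternionic lines, then $p^\sharp p'^\sharp v$ and $p^\sharp\bar{p'^\sharp}v$ are not both zero.}

Otherwise $p$ and $Jp$, and hence $Z$, would kill $p'v$ and $(Jp')v$. This would give $|p'|^2Z^2v=[p',Jp']Zv=0$.

\smallskip
\textit{The irreducible case.} Suppose that $\k\neq0$ and that $Q$ has no proper invariant quaternionic subspace. If $\k=\sp(Q)$, the non-trivial constituents of $Q\otimes Q$ are $\Lambda_r$ and the adjoint module. When $r\geq2$, one of them occurs in $QQv$, by $(*)$ applied to weight vectors. When $r=1$, we have $\Lambda_1=0$. So the lemma holds.

Let $\k\neq\sp(Q)$, and let $y=p^\sharp$ be a highest weight vector, of weight $\omega$. The algebra $\k$ acts faithfully on the irreducible module $V(\omega)$ that $y$ generates. The weight $2\omega$ is not a root. Indeed, that happens only for the standard representation of a symplectic algebra, and irreducibility would give $\k=\sp(Q)$. The rank of $\k$ is at most $r$, so $\k$ has at least $\dim\k-r$ roots. It is therefore enough to show that $\nu\geq\dim\k$, or that the highest root $\gamma$ of each simple factor is a weight of $QQv$, for then all the roots are.

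Suppose that $y^2v=0$. Let $Y$ be a root vector for $-\gamma$. The vector $y'=[Y,y]$ is non-zero and has weight $\omega-\gamma\neq\pm\omega$. So $y$ and $y'$ come from orthogonal quaternionic lines. Applying $Y$ to $y^2v=0$ gives $yy'v=0$. By $(*)$, the vector $y\bar{y'}v$, of weight $\gamma$, is not zero.

Suppose that $y^2v\neq0$, so that $V(2\omega)$ occurs in $QQv\otimes\C$. If $V(\omega)$ is self-dual, its lowest weight is $-\omega$. Then $\omega-\gamma\geq-\omega$ in the dominance order, and the dominant weight $\gamma$ occurs in $V(2\omega)$. If $V(\omega)$ is not self-dual, $V(2\omega)$ is distinct from its conjugate, and $\nu\geq2\dim_\C V(2\omega)$. Let $b$ be the complex dimension of the orbit of $[y]$ in the projective space of $V(\omega)$. The dual of $V(2\omega)$ is the space of restrictions of quadratic forms to the cone over this orbit. Some $b+1$ linear forms are algebraically independent on this cone, so $\nu\geq(b+1)(b+2)$. On the other hand, $\k$ acts on the orbit by holomorphic isometries, and the kernel acts on $V(\omega)$ by scalars. Hence $\dim\k\leq2b+b^2+1\leq\nu$.

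\smallskip
\textit{The general case.} Choose an irreducible quaternionic subspace $Q_1\subset Q$. Next choose $Q_2\subset Q_1^\perp$ irreducible under the kernel of the action on $Q_1$, and so on. We get an orthogonal sum $Q=Q_1\oplus\dots\oplus Q_s$ and a sum of ideals $\k=\k_1\oplus\dots\oplus\k_s$, where $\k_i$ kills $Q_1,\dots,Q_{i-1}$ and acts faithfully and irreducibly on $Q_i$. Call the index $i$ \textit{full} if $\k_i=\sp(Q_i)$. We choose $Q_1$ so that $1$ is not full, if this is possible. We may assume $s\geq2$.

Let $W_i=\k_iQ_iQ_iv$. If $i\geq2$ is full, we add to $W_i$ the space $Q_1Q_iv$. By $(*)$, this space is a non-zero multiple of the standard representation of $\k_i$, which does not occur in $Q_i\otimes Q_i$. Each $W_i$ is a $\k_i$-module without fixed vectors and is killed by $\k_{i+1},\dots,\k_s$. So the $W_i$ are independent subspaces of $\k QQv$.

Consider the numbers $\dim W_i-(\dim\k_i-2\dim_\H Q_i)$. By the irreducible case they are all non-negative, except that the first may equal $-1$ when $1$ is full. In that event, $\k$ induces the whole symplectic algebra on each of its irreducible subspaces. So either $\k_2=0$ or $2$ is full, and in both situations the second number is at least $2$. The sum of these numbers is thus non-negative.
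\end{proof}

\subsubsection{Actions of $\sp(1,k)$}

\begin{prop}\label{prop:sp}
If $\h=\sp(1,k)$, then $n\geq k(2k+3)=2j^2+7j+5$.
\end{prop}

\begin{proof}
Let $Q$ be the largest quaternionic subspace of $U$, let $r=\dim_\H Q$, and let $\k=\l\cap\sp(j)$. The space $[\k,\h_1]$ is quaternionic and lies in $U$, so $\k\subset\sp(Q)$. The algebra $\l\cap\m$ belongs to a compact subgroup of the stabilizer of $x$ and preserves the line $T_-$, so it kills $v$. Since $\dim\h=k(2k+3)+2j+5$, the inequality to be proved reads, when $\l\neq\h$,
\begin{equation}\label{eq:goal}
\dim T/(\h/\l)\geq\dim\l_0+\dim U-2j-2 .
\end{equation}

\textit{Case} (I). Apply Lemma \ref{lem:heis} to the normal space. Its levels $0$ to $4$ have dimensions at least $1$, $\dim U$, $\dim\k-2r-1$, $1$ and $1$. Since $\dim\l_0\leq\dim\k+4$ and $r\leq j$, we get \eqref{eq:goal}.

\textit{Case} (II). Here $Q=\h_1$ and $\k=\sp(j)$. The levels $0$, $1$, $m-1$ and $m$ of $T$ contribute at least $8j+2$. Level $2$ contains $\h_2v\oplus\k QQv$, of dimension at least $3+(2j^2-j-1)$. The total is $2j^2+7j+4$. So the proposition can fail only if
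\begin{equation}\label{eq:tight2}
m=4\quad\text{and level $2$ is isomorphic to }\h_2\oplus\Lambda_j .
\end{equation}

\textit{Case} (III). Write $U=X_0^\perp$. Then $r=j-1$, and $\l_0$ lies in the stabilizer $\sp(j-1)\oplus\sp(1)$ of $X_0$ in $\m$. In particular $\dim\l_0\leq\dim\k+3$. Put $T'=T/(\h/\l+T^\l)$.

Level $0$ of $T'$ is a line, because $\lambda_-=1-m\leq-3$. In level $1$, the space $Uv$ meets $T^\l$ trivially, and $\h/\l$ has dimension at most $3$. So level $1$ of $T'$ has dimension at least $4j-4$.

For level $2$, let $\h'\simeq\sp(1,j)$ be the subalgebra generated by $Q$, $\theta Q$ and $\h_{\pm2}$. It contains $\k\oplus Q\oplus\h_2$. Its image in $\h/\l$ does not contain $T_+$, because $\h'\cap\h_1=Q\subset\l$. So Lemma \ref{lem:heis} applies to the quotient of $T$ by this image. In level $2$, the kernel of the map from that quotient to $T'$ is a trivial $\k$-module, since $\h_{-1}/\theta Q$ is. Hence $\k QQv$ injects into $T'$. With Lemma \ref{lem:extra}, we obtain
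\[
\dim T/(\h/\l)\geq1+\dim T'\geq4j-2+\nu .
\]
If $\nu\geq\dim\k-2r$, the right-hand side is at least $\dim\l_0+2j-3$, which is \eqref{eq:goal}. So the proposition can fail only if we are in the exceptional case of Lemma \ref{lem:heis}, $\l_0$ is the whole stabilizer of $X_0$, and $T'$ contains nothing more than what we have counted. If $m\geq8$, the vectors $X^3v$ with $0\neq X\in U$ are non-zero in $T'$. Thus failure implies that
\begin{equation}\label{eq:tight3}
j\geq2,\quad m=4\quad\text{and level $2$ modulo $\h_{-1}+T^\l$ is isomorphic to }\Lambda_{j-1}.
\end{equation}

\textit{The two remaining situations.} We rule out \eqref{eq:tight2} and \eqref{eq:tight3} together. Choose a maximal torus of $\m$ containing $J$. Its weights on the vectors $p^\sharp$ are $e_0\pm e_i$, $1\leq i\leq j$. Let $p_i$ be a unit vector such that $y_i=p_i^\sharp$ has weight $e_0+e_i$. In situation \eqref{eq:tight3}, we choose the torus so that $X_0^\sharp$ has weight $e_0-e_j$, and we restrict all weights to the subtorus $\{e_j=e_0\}$. In both situations the torus under consideration lies in $\l_0$, and $p_i,Jp_i\in U$.

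The factor $\sp(1)$ of $\l_0\cap\m$ acts trivially on $\Lambda_r$, which is zero or absolutely irreducible under $\k$. So the non-zero weights in level $2$ are among
\[
\pm e_i\pm e_{i'},\qquad\pm e_0\pm e_i,\qquad\pm2e_0\qquad(1\leq i,i'\leq r).
\]
Modulo $T^\l$, the zero weight has multiplicity at most $1+(j-1)$ in situation \eqref{eq:tight2}, and at most $2+(j-2)$ in situation \eqref{eq:tight3}. Both numbers equal $j$.

For $1\leq i,i'\leq j$, the weight $2e_0+e_i+e_{i'}$ is non-zero and is not in the list. Hence $y_iy_{i'}v=0$. Put $\Delta_i=p_i^2+(Jp_i)^2$. In the enveloping algebra, $\bar y_iy_i=\Delta_i+\I Z$ and $[\bar y_i,y_i]=2\I Z$. It follows that
\begin{align*}
\bar y_i^2y_i^2&=(\Delta_i+\I Z)(\Delta_i+3\I Z),\\
\bar y_i\bar y_{i'}y_iy_{i'}&=(\Delta_i+\I Z)(\Delta_{i'}+\I Z)\qquad(i\neq i').
\end{align*}
Apply these identities to $v$ and separate real and imaginary parts:
\[
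Z\Delta_iv=0,\qquad\Delta_i^2v=3Z^2v,\qquad\Delta_i\Delta_{i'}v=Z^2v\quad(i\neq i').
\]
Suppose that $cZv+\sum c_i\Delta_iv\in T^\l$. Applying $Z$ gives $c=0$. Applying $\Delta_i$ gives $2c_i+\sum_{i'}c_{i'}=0$ for every $i$, so all the $c_i$ vanish. We have found $j+1$ vectors of weight zero in level $2$ that are independent modulo $T^\l$. This is a contradiction.
\end{proof}

\subsection{Semi-simple Lie groups of higher rank}\label{ss:rank2}

\begin{prop}\label{prop:rank2}
If $H$ has real rank at least $2$, then $\h$ embeds into $\so(2,n)$.
\end{prop}

\begin{proof}
Let $\mathcal W\subset\a^*$ be the set of Lyapunov exponents of $\mu$. By Lemma \ref{lem:unipotent}, every proper face of its convex hull is a point. So $\mathcal W$ lies on an affine line.

We claim that $\mathcal W$ spans $\a^*$. Suppose that $a\in\a$ is killed by $\mathcal W$. Then $a$ acts trivially on $\h/\l$, so $\l$ contains $[a,\h]$. This space generates the sum of the simple factors on which $a$ has a non-zero component. By Lemma \ref{lem:thurston}, $\rho_x$ is faithful on this ideal. The endomorphism $\rho_x(a)$ is then diagonalizable over $\R$, with eigenvalues $\lambda(a)=0$. Hence $a=0$.

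It follows that the rank is $2$ and that the line containing $\mathcal W$ avoids the origin. So $0$ is not a weight of $\h/\l$, which gives $\a\subset\l$. Moreover, there is $a\in\a$ with $\lambda(a)=-1$ for all $\lambda\in\mathcal W$.

The flow $\e^{ta}$ fixes $x$. Its differential acts on the homogeneous vector fields of degree $i$ on $T$ with eigenvalues of modulus $\e^{(i-1)t}$. Consequently, if $[a,X]=cX$, the vector field of $X$ either is flat at $x$ or has a first non-zero Taylor term of degree $c+1$. Let $\pi(X)$ be this term, or $0$ in the flat case. With the usual sign convention, $\pi$ extends to a morphism from $\h$ to the Lie algebra of polynomial vector fields on $T$. Its kernel is an ideal of flat vector fields, so it is zero by Lemma \ref{lem:thurston}.

The eigenvalues of $\ad a$ are therefore integers at least $-1$. They are symmetric about $0$ and $a\neq0$, so they are exactly $-1$, $0$ and $1$. Proposition \ref{prop:liouville}, applied to the eigenvectors of eigenvalue $1$, shows that $C_x$ is a Lorentz cone and that the quadratic fields in $\pi(\h)$ preserve the constant field $C_x$. So do the constant and linear ones. Thus $\pi(\h)$ consists of conformal vector fields of Minkowski space, and these form the Lie algebra $\so(2,n)$.
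\end{proof}

\subsection{Construction of the critical examples}\label{ss:examples}

The algebras \eqref{eq:list} act on the Einstein universe. For the others it suffices to prove the following statement, because the constant field $C$ descends to the Hopf manifold $(\R^n\setminus\{0\})/\langle2\,\mathrm{id}\rangle$.

\begin{prop}
Let $H=\mathrm{Sp}(1,k)$ and $n\geq k(2k+3)$, or $H=F_4^{-20}$ and $n\geq26$. Then $H$ has a non-trivial representation on $\R^n$ that preserves a $4$-convex cone $C$ of class $C^{1,1/3}$.
\end{prop}

\begin{proof}
Let $V$ be the space of trace-free matrices over the quaternions, respectively the octonions, that are self-adjoint for a Hermitian form of signature $(1,k)$. It is an irreducible $H$-module of dimension $k(2k+3)$, respectively $26$. The eigenvalues of $A$ on $V$ are $0,\pm1,\pm2$, and $\pm2$ are simple. Let $K$ be the maximal compact subgroup fixed by $\theta$, and give $V$ a scalar product for which $-\theta X$ is the adjoint of $X$. Let $v_+$ be a unit vector of weight $2$, and $v_-\in Kv_+$ one of weight $-2$.

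Put $\Lambda=Hv_+=\R_{>0}Kv_+$. By the Bruhat decomposition, $\Lambda=\R_{>0}N^-v_+\cup\R_{>0}v_-$, where $N^-=\exp(\h_{-1}\oplus\h_{-2})$. So for $u\in\Lambda$, the form $\langle\cdot,u\rangle$ is non-negative on $\Lambda$ and vanishes on exactly one of its rays. Therefore
\[
C_0=\{v\in V:\ \langle v,u\rangle>0\text{ for all }u\in\Lambda\}
\]
is an invariant cone, which contains $v_0=v_++v_-$ and has $\Lambda$ in its boundary.

\smallskip
\textit{Two invariant functions on $C_0$.} Let $2p=\dim\h_1+2\dim\h_2$, and set
\[
\Phi(v)=\Big(\int_K\langle v,gv_+\rangle^{-p}\,dg\Big)^{-1/p}.
\]
With this value of $p$, the integrand is a density on the sphere at infinity $\Lambda/\R_{>0}$, so $\Phi$ is $H$-invariant. It is smooth and homogeneous of degree $1$. By the Cauchy--Schwarz inequality, its Hessian at $v$ is negative semi-definite with kernel $\R v$.

The function $\Phi$ tends to $0$ on $\partial C_0$. To see this, let $v\in\partial C_0$, with $\langle v,v_+\rangle=0$ say. The function $g\mapsto\langle v,gv_+\rangle$ on $N^-$ is non-negative and vanishes at the identity. So it is $O(|g|^2)$ for a homogeneous norm $|\cdot|$. Since $N^-$ has homogeneous dimension $2p$, the integral diverges at $v$, and Fatou's lemma concludes.

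Let $\chi\geq0$ be smooth with compact support in $C_0$, and $\chi(v_0)>0$. Set
\[
\Psi(v)=\int_H\int_V\min(0,\langle hv,u\rangle)^2\,\chi(u)\,du\,dh .
\]
If $h=ga^tg'$ with $g,g'\in K$, then $\langle hv,u\rangle=\e^{2t}\langle g'v,v_+\rangle\langle u,gv_+\rangle+O(\e^t)$. This is positive for large $t$, locally uniformly in $u,v\in C_0$. So only a compact part of $H$ contributes. The inner integral is a smooth function of $hv\neq0$, as a linear change of the variable $u$ shows. Hence $\Psi$ is smooth and $H$-invariant on $C_0$. The function $\sqrt\Psi$ is convex and homogeneous of degree $1$, and $\Psi(v_0)=0$.

We have $\liminf\Psi>0$ at every non-zero $v\in\partial C_0\setminus\Lambda$. Indeed, we may assume that $\langle v,v_+\rangle=0$. As $v\notin\R v_-$, the vectors $a^tv/\|a^tv\|$ converge to a unit vector orthogonal to $v_0$. So $\langle a^tv,u\rangle<0$ for some $t$ and some $u$ with $\chi(u)>0$, and Fatou's lemma applies again.

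\smallskip
\textit{The cone.} Write $\R^n=V\oplus V'$, with $H$ acting trivially on $V'$, and set
\[
C=\big\{(v,w)\in C_0\times V':\ \Phi(v)>\sqrt{\Psi(v)+|w|^2}\big\}.
\]
This is an invariant cone containing $v_0$. By the boundary behavior of $\Phi$ and $\Psi$, the part of $\partial C\setminus\{0\}$ lying over $\partial C_0$ is $\Lambda$. The rest is the smooth hypersurface $\Phi=\sqrt{\Psi+|w|^2}$. Its second fundamental form is definite modulo the radial direction. Indeed, the Hessian of $\Phi$ shows that a null tangent vector equals some $(0,\zeta)$ modulo that direction. Tangency gives $\zeta\perp w$, and the Hessian of the square root then gives $\zeta=0$. As $\Lambda$ contains no segment joining two distinct rays, $C$ is strictly convex.

Let $\Sigma$ be the set of rays of $\partial C$ on which $\langle Xv,v\rangle=0$ for all $X\in\h$. It is compact, $K$-invariant and disjoint from $\Lambda$. For $v\in C_0$, the function $h\mapsto\|hv\|$ is proper, so it has a minimum. Hence every ray of $\partial C\setminus\Lambda$ belongs to $Ka^t\Sigma$ for some $t\geq0$.

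\smallskip
\textit{The exponents.} Write the points of the affine chart $\langle\cdot,v_+\rangle=1$ as $v_++y+sv_-$, with $y\perp v_\pm$. In this chart, $C$ is the epigraph $\{s>f(y)\}$ of a convex function $f\geq0$. The element $a^t$ acts by $(y,s)\mapsto(\delta_Ry,R^4s)$, where $R=\e^{-t}$ and $\delta_R$ is diagonal with eigenvalues $R$, $R^2$ and $R^3$. Thus $f\circ\delta_R=R^4f$. The function $f$ is finite near $0$ because $v_0\in C$, so it is finite everywhere and $f(y)=O(|y|^{4/3})$ near $0$. In particular $C$ is $C^1$ along $\Lambda$, hence everywhere.

Let $D(y,y')=f(y')-f(y)-df_y(y'-y)$, and regard $\Sigma$ as a compact set of non-zero values of $y$. We must prove that
\begin{equation}\label{eq:bregman}
|y-y'|^4\lesssim D(y,y')\lesssim|y-y'|^{4/3}
\end{equation}
for $y\in\bigcup_{R\leq1}\delta_R\Sigma$ and bounded $y'$. By $K$-invariance and density, this gives the two required inequalities for all pairs of nearby rays. For the other pairs they follow from strict convexity and compactness.

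Let $\|\cdot\|_\delta$ be a continuous homogeneous norm for the dilations $\delta_R$. Put $R=\max(\|y\|_\delta,\|y'\|_\delta)$, which is bounded, and write $y=\delta_Rz$ and $y'=\delta_Rz'$. We claim that $D(z,z')\approx|z-z'|^2$. If $|z-z'|$ is small, then $\|z\|_\delta\geq1/2$. So $z$ stays in a compact subset of the open set where $f$ is smooth with a positive definite Hessian, and the claim holds. If $|z-z'|$ is bounded below, it holds because $D$ is continuous and positive off the diagonal. Therefore
\[
D(y,y')\approx R^4|z-z'|^2,\qquad R^3|z-z'|\lesssim|y-y'|\lesssim R|z-z'|,\qquad|z-z'|\lesssim1,
\]
and \eqref{eq:bregman} follows.
\end{proof}

\end{document}
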